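\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{addendum}[theorem]{Addendum}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\SW}{\operatorname{SW}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\eu}{\mathrm{e}}

\begin{document}

\title{Exotic $4$--manifolds with signature zero and no involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct closed simply connected smooth $4$--manifolds that admit no smooth involution. For infinitely many $n$, there are infinitely many such manifolds homeomorphic to $\#_{2n-1}(S^2\times S^2)$, and infinitely many homeomorphic to $\#_{2n-1}(\CP\#\CPb)$, all irreducible. They are fiber sums of the signature zero manifolds of Baykur and Hamada with blocks built from homology cylinders whose torsion is not symmetric.
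\end{abstract}

\maketitle

\section{Introduction}

The familiar simply connected $4$--manifolds have involutions in abundance, and many exotic ones are found as double covers or are built around an involution. It is natural to ask whether every closed simply connected smooth $4$--manifold has one. Our main theorem gives a negative answer, in the homeomorphism classes studied by Baykur and Hamada \cite{BH}.

\begin{thma}
For infinitely many $n$, each of $\#_{2n-1}(S^2\times S^2)$ and $\#_{2n-1}(\CP\#\CPb)$ has infinitely many pairwise non-diffeomorphic irreducible smooth structures that admit no diffeomorphism of order two.
\end{thma}

Nothing is assumed about the involution: it may reverse the orientation, be free, or act trivially on homology. In particular, these manifolds are not double covers, branched or unbranched.

The existence problem for exotic structures with signature zero has moved quickly since \cite{BH}. Baykur reached three summands \cite{Baykur}, and a recent preprint reaches one \cite{Pencils}. Several of the new constructions come with free involutions \cite{Baykur,BSS}. Theorem~A concerns the opposite phenomenon, which belongs to the old problem of finding simply connected manifolds with little symmetry; see \cite{Puppe}. Kwasik and Vogel \cite{KV} found simply connected topological $4$--manifolds without locally linear involutions, but their obstruction is the Kirby--Siebenmann invariant, so these are not smoothable. In the smooth category, the closest work we know is that of Chen and Kwasik \cite{CK}, who used knot surgery to limit the finite groups acting on certain exotic $K3$ surfaces. We borrow from them the idea of controlling an action through the basic classes. To our knowledge, no closed simply connected smooth $4$--manifold was previously known to have no smooth involution.

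The manifolds in Theorem~A come from the following result.

\begin{thmb}
There is an integer $s$ with the following property. For infinitely many $n$ and for either parity of the intersection form, there are infinitely many pairwise non-diffeomorphic, irreducible, closed, simply connected $4$--manifolds $X$ of Seiberg--Witten simple type with $b_2^+=b_2^-=2n-1$, each with a class $k_0$ and a primitive isotropic sublattice $I\subset H^2(X)$ of rank $2n-1-s$, such that:
\begin{enumerate}[\rm(i)]
\item $\SW_X(k_0)$ is odd, and every element of $I/2I$ has a representative $v\in I$ for which $\SW_X(k_0+2v)$ is odd;
\item every diffeomorphism of $X$ preserves the orientation and acts on $\Z k_0+I$ as $+1$ or as $-1$.
\end{enumerate}
\end{thmb}

Signature zero matters here because it lets $I$ have nearly half the rank of $H^2(X)$. An involution is then close to $+1$ or to $-1$ on all of the cohomology. In the second case, a dimension count makes $\SW_X(k_0)$ even. In the first case there are many isolated fixed points, and the classes in (i) produce a binary code on them that is too large for the weights its words can have. Knot surgery alone does not give (ii), as Alexander polynomials are symmetric. To get it we insert a homology cylinder whose torsion has a triangle for its Newton polygon.

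We fall short of an asymmetric $4$--manifold: actions of odd order are not excluded. We also do not claim that our examples are symplectic.

\section{Preliminary results}

We collect the gauge theory we use, and prove one lemma on involutions and one on homology cylinders.

\smallskip
\noindent\textit{Conventions}: Manifolds and maps are smooth, and manifolds are oriented. Coefficients are integral unless indicated. On a closed $4$--manifold we identify $H_2$ with $H^2$, and when $H_1$ is torsion-free we identify a spin$^c$ structure with its first Chern class $k$. We write $d(k)=(k^2-2\eu-3\sigma)/4$, call $k$ \emph{basic} if $\SW(k)\neq0$, and say that the manifold has \emph{simple type} if $d(k)=0$ for all basic $k$. Signs of Seiberg--Witten invariants play no role. An \emph{involution} is a diffeomorphism of order exactly two.

\subsection{Seiberg--Witten invariants and gluing}

All the $4$--manifolds in the following list are closed, with $b_2^+>1$.

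\smallskip
\noindent\textit{Adjunction} \cite{KM,MST,OS1,OS2,FS1}. Let $k$ be basic and let $\Sigma$ be a connected embedded surface of genus $g\geq1$ in a non-torsion class. If $\Sigma^2\geq0$, or if $b_1=0$ and the manifold has simple type, then
\begin{equation}\label{eq:adj}
|k\cdot\Sigma|+\Sigma^2\leq 2g-2 .
\end{equation}
If $b_1=0$, $\Sigma^2\geq0$ and equality holds, then $d(k)=0$. A sphere of square zero in a non-torsion class forces all the invariants to vanish. By the blow-up formula, this remains true if the sphere is immersed with only negative double points.

\smallskip
\noindent\textit{Symplectic manifolds} \cite{Taubes}. A symplectic manifold with canonical class $K$ has simple type and $\SW(K)=\pm1$. Any basic class $k\neq K$ satisfies $k\cdot[\omega]<K\cdot[\omega]$.

\smallskip
\noindent\textit{Torus surgery} \cite{MMS}. Let $T$ be a torus of square zero with meridian $\mu$, and let $\gamma$ be a push-off of a curve on $T$. Fill the exterior of $T$ along $\mu$, $\gamma$ or $\mu+\gamma$. For each filling, add up the invariants of all spin$^c$ structures with a given restriction to the exterior. The third sum is the sum of the first two, up to the signs of the terms.

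\smallskip
\noindent\textit{Fiber sum} \cite{MST}. Let $X$ be the sum of $X_1$ and $X_2$ along a surface $F$ of square zero and genus $g\geq2$ which is primitive in both. Call a class $k$ \emph{extremal} if $k\cdot F=2g-2$. Suppose that the three manifolds have torsion-free $H_1$ and that $H^1(X_2)\to H^1(F)$ is onto, so that all rim tori are null-homologous in $X$. Then the extremal basic classes $k$ of $X$ with $d(k)=0$ are in bijection with the pairs $(k_1,k_2)$ of such classes of $X_1$ and $X_2$. The class $k$ agrees with $k_i$ on $X_i\setminus F$, and $\SW_X(k)=\pm\SW_{X_1}(k_1)\SW_{X_2}(k_2)$.

\smallskip
\noindent\textit{Products} \cite{MT,Baldridge}. Let $M$ be a closed $3$--manifold with $H_1(M)$ free of rank at least two. The polynomial $\sum\SW_{S^1\times M}(k)\,e^k$ is, up to sign, the symmetrized Milnor torsion of $M$, in which $c\in H_1(M)$ is replaced by $e^{2[S^1\times c]}$.

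\subsection{Involutions and parity}

An orientation-preserving involution $\iota$ of $X$ splits $H^2(X;\Q)$ orthogonally into its $\pm1$--eigenspaces $H_+$ and $H_-$. Part (a) of the next lemma is the case $p=2$ of the vanishing theorem of Fang and Nakamura \cite{Fang,Nakamura}. Part (b) is familiar from real Seiberg--Witten theory \cite{TW,Baraglia}. We include their common proof.

\begin{lemma}\label{lem:parity}
Let $X$ be closed and simply connected with $b_2^+>1$. Let $k$ be a characteristic class with $d(k)=0$ whose Dirac operator has complex index $n$, and let $\iota$ be an orientation-preserving involution.
\begin{enumerate}[\rm(a)]
\item If $\iota^*k=k$, then $\iota$ lifts to an involution of the spin$^c$ structure. Let $n_0$ and $n_1$ be the indices on its two eigenspaces. If $b^+(H_+)\geq1$ and $2n_j<1+b^+(H_+)$ for $j=0,1$, then $\SW_X(k)$ is even.
\item If $\iota^*k=-k$ and $n<b^+(H_-)$, then $\SW_X(k)$ is even.
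\end{enumerate}
\end{lemma}

\begin{proof}
Take an invariant metric and a lift $\tilde\iota$ to the spinors, linear in case (a) and antilinear in case (b). Since $H^1(X)=0$, its square is a gauge transformation of the form $e^{i\theta}$, and it commutes with $\tilde\iota$. In case (a), $\theta$ is invariant, and $e^{-i\theta/2}\tilde\iota$ has square $1$. In case (b), $\theta+\theta\circ\iota=2\pi l$ for an integer $l$, and $e^{-i(\theta-\pi l)/2}\tilde\iota$ has square $\pm1$. The corrected lift is a symmetry of the monopole map. It acts on forms by $\iota^*$ in case (a) and by $-\iota^*$ in case (b).

Take an equivariant finite-dimensional approximation \cite{BF}
\[
f\colon V\oplus U\to V'\oplus U\oplus H^+,
\]
where $V,V'$ are complex, $U$ is real and $\dim V-\dim V'=n$. Choose a small nonzero $\eta\in H^+$ fixed by the lift. In case (b) this is possible since $n=(1+b_2^+)/2>0$. Then $f-\eta$ defines a section of a vector bundle over $P=((V\setminus0)\times U)/S^1$ with compact zero set, and $\SW_X(k)$ counts its zeros. The lift induces an involution of $P$ and of the bundle, for which the section is equivariant.

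Over the fixed set of $P$, the section takes values in the fixed subbundle. In case (a), its zero set there has two parts, of expected dimensions $2n_j-1-b^+(H_+)$. In case (b), the fixed set is empty if the lift has square $-1$, and otherwise the expected dimension is $n-b^+(H_-)$. These numbers are negative, so a small equivariant perturbation removes all fixed zeros. A further one achieves transversality on the free part, and the zeros then come in pairs.
\end{proof}

\subsection{Homology cylinders}

Let $F$ be a closed surface of genus $g\geq6$. Fix disjoint one-holed subsurfaces $F'$ and $H$ of genera $g-1$ and $1$, and a point $p$ outside both. A \emph{homology cylinder} is a cobordism $C$ from $F_0=F$ to $F_1=F$ for which both inclusions are homology isomorphisms. We call $C$ \emph{admissible} if it is a product outside $F'$, it induces the identity on $H_1(F)$, and $\pi_1(C)$ is normally generated by $\pi_1(F_0)$. The torsion of the pair $(C,F_0)$ is then an element $\tau(C)\in\Z[H_1(F')]$, defined up to a signed monomial, with augmentation $\pm1$. Stacking preserves admissibility and multiplies torsions.

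The first examples are the $3$--dimensional form of knot surgery \cite{FS2}. Let $c\subset F'$ be a non-separating simple closed curve and let $q\geq3$ be odd. Remove a neighborhood of $c\times\frac12$ from $F\times[0,1]$. Glue in the exterior of the $(2,q)$ torus knot, sending its meridian to a push-off of $c$ and its longitude to the meridian of $c$. Killing $c$ kills the knot group, and hence the meridian of $c$. So the result $C(c,q)$ is admissible, with
\[
\tau(C(c,q))=1-c+c^2-\dots+c^{q-1}.
\]
The second example uses the asymmetry of the torsion of pretzel surfaces, which we learned from \cite{FJR}.

\begin{lemma}\label{lem:triangle}
There is an admissible cylinder $C_\triangle$ such that the Newton polytope of $\tau(C_\triangle)$ is a triangle whose sides have lattice length one.
\end{lemma}

\begin{proof}
Let $R\subset S^3$ be the pair of pants made of two disks and three bands with $-1$, $2$ and $3$ full twists. Its exterior $E$ is a handlebody, and $\partial E$ consists of two copies $R_\pm$ of $R$ and three annuli. The meridians of the bands give $\pi_1(E)=\langle x,y,z\mid xyz\rangle$, and $\pi_1(R_+)$ is generated by $u=x^{-1}y^{-2}$ and $w=y^2z^{-3}$. In the free basis $u,y$ of $\pi_1(E)$ we have
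\[
w=u^{-1}y^{-1}u^{-1}y^{-1}u^{-1}y .
\]
Thus $u$ and $w$ normally generate $\pi_1(E)$ and form a basis of $H_1(E)$. By duality, $R_-\subset E$ is a homology isomorphism as well. The torsion of $(E,R_+)$ is the Fox derivative
\[
\partial w/\partial y=-u^{-1}y^{-1}-u^{-2}y^{-2}+u^{-3}y^{-2},
\]
whose Newton polytope is a triangle with primitive sides.

Embed $R$ in $F'$ with connected complement, so that $L=H_1(R)$ is an isotropic direct summand of $H_1(F')$. Replace $R\times[0,1]\subset F\times[0,1]$ by $E$, with $R_+$ at the bottom. This gives a homology cylinder with the same torsion, whose group is normally generated by $\pi_1(F_0)$. The symplectic automorphism it induces on $H_1(F)$ fixes the image $L^\perp$ of $H_1(F\setminus R)$. Such automorphisms correspond to symmetric integral $2\times2$ matrices, and they are generated by the Dehn twists along the three components of $\partial R$. Composing with a product of these twists makes the cylinder admissible.
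\end{proof}

\section{Signature zero $4$--manifolds with rigid basic classes}

In this section we prove Theorem~B. We first determine the extremal basic classes of the manifolds of Baykur and Hamada when the fiber genus is large. We then sum these manifolds with many blocks.

\subsection{The manifolds of Baykur and Hamada}

We need the following features of the construction in \cite[\S\S4.1--4.2]{BH}. For each $g\geq6$ and either parity, there is a simply connected symplectic manifold $Z=Z_g$ of that parity, with $\eu=4g$ and $\sigma=0$. It is obtained by Luttinger surgeries on a genus--$g$ Lefschetz fibration $\mathcal Z\to\Sigma_2$ with a section $S$ of square zero.

Split the base into one-holed tori $B_1,B_2$. In the fiber $F$, let $H$ be the last handle, let $F'$ carry the other handles, and let $p=F\cap S$. The critical values lie in $B_1$, and the monodromy is supported over $B_1$ and in the first five handles of $F'$. At least one vanishing cycle is non-separating, and at most one is separating. The surgery tori are products of curves, lying in $H\times\Sigma_2$ and in $F'\times B_2$. They miss $S$, the singular fibers and a regular fiber $F$, and we keep the same names for these surfaces in $Z$. Passing from $g=6$ to larger $g$ inserts handles into the fiber near $p$, and the additional surgery tori lie in the product of the new handles with $B_2$. In particular, the exterior of $S$ in $Z_6$ embeds in $Z_g$.

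Lastly, $\pi_1(Z\setminus F)=1$. Indeed, the calculation of $\pi_1(Z)$ in \cite{BH} uses two Lefschetz thimbles and \cite[Proposition~2]{BH}, which concerns products of punctured surfaces. It is therefore valid in the complement of $F$, where it kills the loops of $S\setminus F$. The meridian of $F$ is one of these loops.

\begin{proposition}\label{prop:Z}
For all sufficiently large $g$, the canonical class $K$ is the only extremal basic class of $Z_g$.
\end{proposition}

\begin{proof}
Let $\Lambda_0$ be the orthogonal complement of $\langle F,S\rangle$ in $H_2(Z_6)$. It is unimodular of rank $20$ and signature zero, so it is rationally spanned by classes of positive square. Represent these once and for all by surfaces in $Z_6\setminus(F\cup S)$. The products of curves in the $g-6$ new handles with curves in $B_1$ give a unimodular lattice $\Lambda_1\subset H_2(Z_g)$ of rank $4(g-6)$, spanned by tori of square zero. Counting ranks gives an orthogonal decomposition
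\[
H_2(Z_g)=\langle F,S\rangle\oplus\Lambda_0\oplus\Lambda_1 .
\]

Let $k$ be an extremal basic class. By \eqref{eq:adj}, it vanishes on $\Lambda_1$, its component $\kappa$ in $\Lambda_0$ lies in a finite set independent of $g$, and $k\cdot S\in\{0,\pm2\}$. Since
\[
8g=k^2=2(2g-2)(k\cdot S)+\kappa^2,
\]
we must have $k\cdot S=2$ when $g$ is large. So $k-K$ is orthogonal to $F$ and $S$. If there is a reducible fiber, then \eqref{eq:adj} gives $k\cdot D\leq K\cdot D$ for each of its two components $D$. Adding the two inequalities shows that both are equalities. By \eqref{eq:adj} again, $k-K$ is orthogonal to the core tori of the surgeries. It is therefore represented by a cycle $A$ in their exterior, which is also a cycle in $\mathcal Z$.

In the Gompf--Thurston construction \cite[\S10.2]{GS}, the fiberwise form can be taken in any class that is positive on all fiber components. The construction can be made relative to the region where the fibration is a product, provided the class agrees there with that of the area form of the fiber. We take the class $S$ if all fibers are irreducible, and otherwise $S-\frac12D$, where $D$ is the component missing $S$. The resulting symplectic class on $\mathcal Z$ is a combination of $S$, $F$ and $D$, so $A$ has area zero. The surgeries do not change the form along $A$. Hence $k\cdot[\omega]=K\cdot[\omega]$ in $Z_g$, and $k=K$ by Taubes's theorem.
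\end{proof}

From now on we fix one such $g$ that works for both parities.

\subsection{The blocks}

Let $C$ be an admissible cylinder, and let $M$ be obtained by identifying its two ends. Then $S^1\times M$ contains $(F\setminus F')\times T^2$. Let $x$ be the circle of $T^2$ coming from $S^1$, and let $y$ be the one lying in $M$. Let $a,b\subset H$ be curves meeting once, and let $a',a''$ be disjoint parallels of $a$. Perform surgery on $a'\times x$ with slope $\mu+x$ and on $a''\times y$ with slope $\mu+y$, using the product framings. Call the result $N=N(C)$. It contains a fiber $F$ and the torus $S_N=p\times T^2$. These have square zero and meet once, and $\eu(N)=\sigma(N)=0$.

\begin{proposition}\label{prop:N}
The manifold $N$ has the following properties.
\begin{enumerate}[\rm(a)]
\item The group $\pi_1(N\setminus\nu F)$ is normally generated by $\pi_1(F)$, and $H_1(N)\cong H_1(F)$.
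\item There is an orthogonal decomposition $H_2(N)=\langle F,S_N\rangle\oplus U$, where $U$ is even and unimodular of rank $4(g-1)$. The tori $c\times x$, for curves $c\subset F'$, span a primitive isotropic sublattice $I_N\cong H_1(F')$ of half rank in $U$.
\item For some class $k_N$ and a suitable sign in the isomorphism $I_N\cong H_1(F')$, the extremal basic classes of $N$ are the classes $k_N+2v$ with $v$ in the support of $\tau(C)$. They have $d=0$, and their invariants are the coefficients of $\tau(C)$ up to sign.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) The surgery tori have dual tori $b\times y$ and $b\times x$. So their meridians are commutators in which one entry is conjugate to $b$, and they die when $\pi_1(F)$ is killed. The surgeries then kill $x$ and $y$, and $\pi_1(C)$ dies by admissibility. The meridians are null-homologous in the exterior and $H_1(M)=H_1(F)\oplus\Z y$, which gives $H_1(N)$.

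(b) Since $C$ induces the identity on homology, each curve $c\subset F'$ sweeps out a closed surface $c_y$ in the part of $M$ lying over $F'$. The surfaces $c_y$ are mutually orthogonal and have square zero, as are the tori $c\times x$. The pairing between the two families is, up to sign, the intersection form of $F'$. All these surfaces can be taken disjoint from $F$, $S_N$ and the surgery tori. They span the required lattice $U$, since $b_2(N)=4g-2$.

(c) The twisted chain complex of $M$ is the mapping cone of $i_0-y\,i_1$, where $i_0,i_1$ are induced by the inclusions of $F$ in $C$. Both are chain equivalences over the fraction field of $\Z[H_1(F)]$. Expanding in $y$, we see that the torsion of $M$ has lowest coefficient $\tau(C)$ and degree span $-\eu(F)=2g-2$. By the formula for products and the symmetry of the invariants, (c) holds for $S^1\times M$.

We now apply the surgery formula twice. Filling along $x$ makes $p\times x$ bound an embedded disk with the product framing. This compresses $p\times T^2$ to a sphere of square zero that meets $F$ once, so the invariants of that filling vanish. The same holds for the filling along $y$ in the second step. The sums in the formula run over translates of a class by multiples of the surgery torus or of the new core. The new cores are null-homologous. No two extremal basic classes of $S^1\times M$ differ by a nonzero combination of $a\times x$ and $a\times y$, because $\tau(C)\in\Z[H_1(F')]$. So each sum has at most one nonzero term, and (c) holds for $N$.
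\end{proof}

\subsection{The fiber sums}

\begin{proof}[Proof of Theorem~B]
Choose simple closed curves $c_1,\dots,c_{2g-2}$ forming a basis of $H_1(F')$, and a simple closed curve $c_0\subset F'$ homologous to their sum. Let $m$ be a large integer. Choose distinct odd integers $q_{ij}\geq3$, for $0\leq i\leq2g-2$ and $1\leq j\leq m$, with $q_{ij}$ much larger than $q_{0j}$ whenever $i\geq1$. Let $C_j$ be the stack of $C_\triangle$ and the cylinders $C(c_i,q_{ij})$. Let $N_j=N(C_j)$, with lattices $U_j\supset I_j$. Form
\[
X=Z\mathbin{\#_F}N_1\mathbin{\#_F}\cdots\mathbin{\#_F}N_m
\]
along $m$ parallel copies of $F$ in $Z$, using product gluings. Put
\[
n=g+(g-1)m,\qquad I=I_1\oplus\dots\oplus I_m,\qquad s=2g-1 .
\]

\smallskip
\noindent\underline{Topology of $X$}: The loops of $F$ die in $Z\setminus\nu F$. By Proposition~\ref{prop:N}(a), each $N_j\setminus\nu F$ has trivial image in $\pi_1(X)$. This kills the meridians of the $m$ fibers, so $\pi_1(X)$ is a quotient of $\pi_1(Z)=1$. The section $S$ and the tori $S_{N_j}$ join to form a surface $S^+$ of genus $m+2$ and square zero. Let $\Lambda$ be the orthogonal complement of $\langle F,S\rangle$ in $H_2(Z)$. As $\eu(X)=4n$, a rank count gives
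\[
H_2(X)=\langle F,S^+\rangle\oplus\Lambda\oplus U_1\oplus\dots\oplus U_m .
\]
So $X$ has the parity of $Z$, and $b_2^\pm(X)=2n-1$. The lattice $I$ is primitive and isotropic, of rank $2(g-1)m=2n-1-s$.

\smallskip
\noindent\underline{Basic classes}: Let $k$ be basic. It is orthogonal to the tori spanning $I$, so its component in $\bigoplus U_j$ lies in $I$. As in Proposition~\ref{prop:Z}, its component $\kappa\in\Lambda$ lies in a finite set independent of $m$ and the $q_{ij}$. Therefore
\[
8(g-1)(m+1)+8=8n\leq k^2=2(k\cdot F)(k\cdot S^+)+\kappa^2 .
\]
We have $|k\cdot S^+|\leq2(m+1)$, and $k\cdot F$ is even with $|k\cdot F|\leq2g-2$. For large $m$ this forces $k$ or $-k$ to be extremal. In particular, $X$ has simple type.

Now apply the fiber sum formula $m$ times, using Propositions~\ref{prop:Z} and~\ref{prop:N}. Regard $\tau(C_j)$ as an element of $\Z[I_j]$ and put $\tau=\prod_j\tau(C_j)$. We find that the basic classes of $X$ form the set $\mathcal B\cup-\mathcal B$, where
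\[
\mathcal B=k_1+2\operatorname{supp}\tau
\]
for some class $k_1$ with $k_1\cdot I=0$ and $k_1^2=8n$. Their invariants are the coefficients of $\tau$ up to sign.

The difference of two basic classes has square $0$ or $32n$, and never $-4$. By the connected sum theorem, Donaldson's theorem and the blow-up formula, $X$ is irreducible.

\smallskip
\noindent\underline{Property (i)}: Modulo $2$, the polynomial $\tau(C_j)$ is the product of $R_j=\tau(C_\triangle)\tau(C(c_0,q_{0j}))$ with the sum of all monomials in a box whose sides have lengths $q_{ij}-1$, $i\geq1$. If these sides are long compared with the support of $R_j$, then $\tau(C_j)$ has a smaller box, containing a unit cube, on which every coefficient is congruent to the augmentation of $R_j$, and so is odd. The blocks use independent variables. Hence $\tau$ has odd coefficients at all the vertices of a unit cube in $I$. We let $k_0\in\mathcal B$ correspond to one of these vertices.

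\smallskip
\noindent\underline{Orientation}: Take a non-separating vanishing cycle $\delta\subset F'$ of $\mathcal Z$, with a vanishing path in $B_1$. Its thimble misses the surgery tori of $Z$. Extend it by an annulus to the torus $\delta\times x\subset N_1$, placed in the product collar of $C_1$ next to the summing fiber. This torus is essential by Proposition~\ref{prop:N}(b), and the extended thimble is a compressing disk for it with framing $\pm1$. Compressing gives an immersed sphere with one double point, in a nonzero class of square zero. The double point is positive, since $X$ has a basic class. An orientation-reversing diffeomorphism would turn this into a sphere with one negative double point, which is impossible for the same reason.

\smallskip
\noindent\underline{Property (ii)}: Let $f$ be a diffeomorphism of $X$. Two basic classes lie in the same one of $\pm\mathcal B$ exactly when their difference has square zero. So there is a sign $\epsilon$ such that $\varphi=\epsilon f^*$ preserves $\mathcal B$. Then $\varphi$ preserves $I$, which is the saturation of the span of the differences of elements of $\mathcal B$. It also preserves the Newton polytope $\Pi$ of $\tau$ up to translation.

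Let $T_{ij}\in I_j$ be the primitive class corresponding to $c_i$. The polytope $\Pi$ is the Minkowski sum of triangles $\Delta_j\subset I_j\otimes\mathbb R$ and of segments of lattice length $q_{ij}-1$ in the pairwise non-parallel directions $T_{ij}$. It has edges in each direction $T_{ij}$, and these have lattice length $q_{ij}-1$ or $q_{ij}$. All its other edges have length one. Since the $q_{ij}$ are distinct odd integers, $\varphi(T_{ij})=\pm T_{ij}$ for all $i$ and $j$. The relation $T_{0j}=\sum_{i\geq1}T_{ij}$ shows that $\varphi$ acts on $I_j$ by a single sign $\epsilon_j$.

Cancelling the segments, we see that $\sum\epsilon_j\Delta_j$ is a translate of $\sum\Delta_j$. The triangles lie in independent subspaces and are not centrally symmetric, so every $\epsilon_j$ equals $1$. Thus $\varphi$ is the identity on $I$. It then acts on the finite set $\mathcal B$ by a translation, which must be trivial. So $f^*=\epsilon$ on $\Z k_0+I$.

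\smallskip
Finally, the largest edge length of $\Pi$ is a diffeomorphism invariant of $X$. Increasing one of the $q_{ij}$ with $i\geq1$ gives infinitely many diffeomorphism types for each large $m$.
\end{proof}

\section{Exotic smooth structures without involutions}

\subsection{The obstruction}

\begin{theorem}\label{thm:obstruction}
For every $s\geq1$ there is an $n_0$ with the following property. Let $X$ be a closed simply connected $4$--manifold of simple type with $b_2^\pm=2n-1$, where $n\geq n_0$. Suppose that a class $k_0$ and a primitive isotropic sublattice $I$ of rank $r=2n-1-s$ satisfy {\rm(i)} and {\rm(ii)} of Theorem~B. Then $X$ admits no involution.
\end{theorem}

\begin{proof}
We take $n$ large enough that
\begin{equation}\label{eq:large}
r>n>2s\qquad\text{and}\qquad 2^{\,r-10s}>2(4n+1)^{8s}.
\end{equation}
Every basic class has square $8n$, so its Dirac operator has index $n$. Suppose that $\iota$ is an involution. By (ii), it preserves the orientation and acts on $\Z k_0+I$ by a sign.

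\smallskip
\noindent\underline{The sign is not $-1$}: Otherwise the nondegenerate space $H_-$ contains the isotropic lattice $I$, so $b^+(H_-)\geq r>n$. By Lemma~\ref{lem:parity}(b), $\SW_X(k_0)$ is even, contrary to (i).

\smallskip
\noindent\underline{The fixed set}: We may now assume that $\iota$ fixes $k_0$ and $I$. Then $b^\pm(H_+)\geq r$, and hence $b^\pm(H_-)\leq s$. By Lemma~\ref{lem:parity}(a), $\iota$ lifts to an involution of the spin$^c$ structure $k_0$. Along a fixed surface, the lift has both eigenvalues $\pm1$ on the positive spinors, and the $+1$--eigenline determines an orientation of the surface. So $\Fix(\iota)$ consists of a finite set $\mathcal P$ and orientable surfaces $R$, of genera $g_R$.

The Lefschetz formula and Smith's inequality \cite{Bredon} give
\begin{equation}\label{eq:smith}
\eu(\Fix(\iota))=4n-2\dim H_-\geq4n-4s,\qquad \dim H_*(\Fix(\iota);\F_2)\leq4n .
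\end{equation}
In particular, the fixed set is not empty. Subtracting, we get $\sum g_R\leq s$. The $G$--signature theorem \cite{AS} gives
\[
\sum R^2=\sigma(H_+)-\sigma(H_-)=-2\sigma(H_-)\geq-2s .
\]
For a basic class $k$ we have $|k\cdot R|+R^2\leq2g_R$. This is clear if $R$ is null-homologous, and otherwise it follows from \eqref{eq:adj} after adding a trivial handle to $R$. Therefore
\begin{equation}\label{eq:surfaces}
\sum_R|k\cdot R|\leq4s .
\end{equation}

\smallskip
\noindent\underline{Signs at the isolated fixed points}: Let $k$ be an invariant class with $\SW_X(k)$ odd, and choose a lift of $\iota$ of order two, with eigenspace indices $n_+$ and $n_-$. At $P\in\mathcal P$ the lift acts on the positive spinors by a sign $\varepsilon_P$, and on the negative spinors by $-\varepsilon_P$. The equivariant index theorem \cite{AS} reads
\[
4(n_+-n_-)=\sum_{P\in\mathcal P}\varepsilon_P+\sum_R\pm\,k\cdot R .
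\]
By Lemma~\ref{lem:parity}(a), one of $n_\pm$ is at least $(1+r)/2=n-s/2$. Since $n_++n_-=n$, this means that $|n_+-n_-|\geq n-s$. With \eqref{eq:surfaces} we obtain
\begin{equation}\label{eq:signs}
\Bigl|\sum_{P\in\mathcal P}\varepsilon_P\Bigr|\geq4n-8s .
\end{equation}
Comparing with \eqref{eq:smith}, we draw two conclusions. First, $4n-8s\leq|\mathcal P|\leq4n$, so the fixed surfaces have total mod~$2$ Betti number at most $8s$. Second, all but at most $4s$ of the signs $\varepsilon_P$ agree.

\smallskip
\noindent\underline{A binary code}: Let $G=\langle\iota\rangle$, and consider the spectral sequence of the Borel construction, with coefficients in $\Z$ or in $\F_2$. Since there is a fixed point, no differential hits the bottom row. The top class also survives, as it lifts to the equivariant class of a fixed point. In particular, every invariant class in $H^2(X)$ lifts to $H^2_G(X)$. Lifting a basis of $I$, we obtain equivariant line bundles $L_v$, depending additively on $v\in I$, with $c_1(L_v)=v$. Reducing their equivariant Chern classes modulo $2$ and restricting gives a linear map
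\[
\rho\colon I/2I\to H^2_G(\Fix(\iota);\F_2).
\]

We claim that $\dim\ker\rho\leq2s$. Let $w$ generate $H^1(G;\F_2)$. If $\rho(v)=0$, then by the localization theorem \cite{Bredon} the equivariant class of $L_v$ is killed by some power $w^l$ with $l\geq1$. The spectral sequence over $\F_2$ degenerates, so $v$ maps to zero in
\[
H^l\bigl(G;H^2(X;\F_2)\bigr)=\ker(1+\iota^*)/\operatorname{im}(1+\iota^*).
\]
The rank of $1+\iota^*$ modulo $2$ is at most the rational rank of $1-\iota^*$, which is $\dim H_-\leq2s$. As $I$ is primitive, $I/2I$ injects into $H^2(X;\F_2)$, and the claim follows.

The component of $\rho$ at the isolated fixed points is the map $\lambda\colon I/2I\to\F_2^{\mathcal P}$ for which $\iota$ acts on the fiber of $L_v$ at $P$ by $(-1)^{\lambda_P(v)}$. The fixed surfaces contribute at most $8s$ to the dimension of the target of $\rho$. Hence
\begin{equation}\label{eq:rank}
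\operatorname{rank}\lambda\geq r-10s .
\end{equation}

On the other hand, represent any element of $I/2I$ by a $v$ as in (i). The spin$^c$ structure $k_0+2v$ is the tensor product of $k_0$ with $L_v$, so its signs are those of $k_0$ multiplied by $(-1)^{\lambda_P(v)}$. Both systems of signs satisfy \eqref{eq:signs}. So $\lambda(v)$ differs from a constant vector in at most $8s$ places. There are at most $2(4n+1)^{8s}$ such vectors, which contradicts \eqref{eq:large} and \eqref{eq:rank}.
\end{proof}

\begin{proof}[Proof of Theorem~A]
In Theorem~B, the number $s$ is fixed while $n$ is unbounded. For $n\geq n_0$, the manifolds it provides have no involution by Theorem~\ref{thm:obstruction}. By Freedman's theorem \cite{Freedman}, they are homeomorphic to $\#_{2n-1}(S^2\times S^2)$ or to $\#_{2n-1}(\CP\#\CPb)$, according to their parity.
\end{proof}

\subsection{Further results and remarks}

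\begin{addendum}
Let $X$ be one of the manifolds constructed for Theorem~A. Any compact Lie group acting smoothly and effectively on $X$ is finite of odd order, and it fixes every basic class. Moreover, $X$ is not a regular cover of even degree of any smooth $4$--manifold or $4$--orbifold.
\end{addendum}

\begin{proof}
A compact Lie group without an element of order two contains no circle, so it is finite of odd order. It then acts on $\Z k_0+I$ by $+1$. The last statement follows by considering the deck group.
\end{proof}

\begin{remark}
The cylinder $C_\triangle$ is needed in our proof. Without it, $X$ is obtained by knot surgeries on a symplectic manifold, and its Seiberg--Witten polynomial is preserved by negating $I$ while fixing the center of $\mathcal B$. This is the way a hyperelliptic involution of one factor acts on a product of surfaces, and Lemma~\ref{lem:parity} does not exclude it. The price is that $X$ is no longer given as a symplectic sum. We do not know whether Theorem~A holds with symplectic examples.
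\end{remark}

\begin{remark}
Our values of $n$ are all the large members of an arithmetic progression, and we have not estimated the smallest one. It would be interesting to know whether an exotic $S^2\times S^2$ can be free of involutions.
\end{remark}

\begin{remark}
For an action of odd prime order $p$, the local terms in the equivariant Dirac index grow with $p$, so there is no analogue of \eqref{eq:signs} that is uniform in $p$. Any obstruction would have to be a smooth one, since Edmonds \cite{Edmonds} constructed locally linear actions of every odd prime order on every closed simply connected $4$--manifold. If our manifolds admit no smooth action of odd prime order, then they are asymmetric. We leave this open.
\end{remark}

\end{document}
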